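\documentclass[reqno]{amsart}
\usepackage[margin=1.4in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,linktocpage]{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\rk}{rk}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

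\begin{document}

\title[Strong convergence for the discrete Fourier transform]
{The strong convergence problem for the\\ discrete Fourier transform}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the limiting operator norm of every polynomial in a random diagonal
matrix and an independent random circulant matrix. Let $F$ be the unitary
Fourier matrix of order $N$, and let $A$ and $B$ be independent diagonal matrices
with bounded i.i.d.\ entries. We prove that $A$ and $FBF^*$ are strongly
asymptotically free as $N\to\infty$ through all integers. It follows that, for
$\alpha+\beta\leq1$, the norm of a random $\alpha N\times\beta N$ submatrix of
$F$ tends in probability to
\[
\sqrt{\alpha(1-\beta)}+\sqrt{\beta(1-\alpha)}.
\]
For $\alpha=\beta$ this is the limit conjectured by Tropp in 2008. Limited
independence suffices, so the theorem also covers random polynomial phases
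modulo a prime. The proof adapts the polynomial method to moments which depend
on the arithmetic of $N$. Its main inputs are an exact evaluation of a
multidimensional character sum and a M\"obius inversion over the small divisors
of $N$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A basic question of harmonic analysis is how far a function and its Fourier
transform can be concentrated at the same time. On $\Z/N\Z$ this is a question
about submatrices of
\[
F=N^{-1/2}\big(e(xy/N)\big)_{x,y\in\Z/N\Z}.
\]
Let $F_{S,T}$ be the submatrix with rows in $S$ and columns in $T$. Unitarity
gives the trivial bound
\[
\|F_{S,T}\|\leq1.
\]
The inequality is strict exactly when the \emph{spikes} (standard basis vectors)
indexed by $S$ and the \emph{sines} (columns of $F$) indexed by $T$ are linearly
independent. The difference $1-\|F_{S,T}\|$ is the least eigenvalue of their
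Gram matrix.

Donoho and Stark \cite{DS} proved independence for $|S||T|<N$. For prime $N$,
Tao \cite{Ta} proved it for $|S|+|T|\leq N$, by an algebraic argument that gives
no uniform gap. For random sets, Cand\`es and Romberg \cite{CR} obtained a
uniform gap when $|S|+|T|\leq cN/\sqrt{\log N}$, and Tropp \cite{Tr} extended
the range to $cN$, with a small constant $c$. Tropp also made a sharp prediction,
which he called the \emph{quartercircle law}: for independent random sets of
density $\alpha<1/2$, the expected norm should tend to
$2\sqrt{\alpha(1-\alpha)}$.

The bulk of the spectrum is well understood. Tulino, Caire, Shamai and Verd\'u
\cite{TCSV} showed that a random diagonal matrix and the Fourier conjugate of
another are asymptotically free. Farrell \cite{Fa} found the limiting
distribution of the singular values of $F_{S,T}$, and Anderson and Farrell
\cite{AF} proved asymptotic freeness for a wide class of randomized Hadamard
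matrices. Haikin, Zamir and Gavish \cite{HZG} observed the same law numerically
for random subsets of many frames; see Kunisky \cite{Ku} for limit theorems in
that setting and for a discussion of the largest eigenvalue. A limiting
distribution is unaffected by $o(N)$ singular values, so it bounds the norm only
from below.

A family of random matrices is said to converge \emph{strongly} if, for every
polynomial in the family, the norm converges along with the trace. Haagerup and
Thorbj\o rnsen \cite{HT} established this for Gaussian matrices, Collins and
Male \cite{CM} for Haar unitaries, and Bordenave and Collins \cite{BC} for
random permutations. Bandeira, Boedihardjo and van Handel \cite{BBH} treated
many structured Gaussian models, under a noncommutativity hypothesis which
excludes diagonal and circulant matrices. Chen, Garza-Vargas, Tropp and van
Handel \cite{CGTH} introduced the \emph{polynomial method}, which applies when
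the expected traces are rational functions of $N$.

In this paper we prove strong convergence for the diagonal--circulant model of
\cite{TCSV}, for every order $N$. The limit predicted by Tropp is the case of a
product of two projections.

\subsection{Main results}
Let $\Omega_1$ and $\Omega_2$ be probability spaces. Fix bounded measurable
functions $\varphi_1,\dots,\varphi_r$ on $\Omega_1$ and $\psi_1,\dots,\psi_s$ on
$\Omega_2$. For each $N$, let $X_x$ and $Y_y$ $(x,y\in\Z/N\Z)$ be random points
of $\Omega_1$ and $\Omega_2$, distributed according to the given measures. We
call these variables \emph{sufficiently independent} if any $k_N$ of the $2N$
variables are independent, where $k_N/\log N\to\infty$. Full independence is a
special case. Put
\[
A_i=\diag\big(\varphi_i(X_x)\big)_x,\qquad
B_j=F\diag\big(\psi_j(Y_y)\big)_yF^*.
\]
We view $\varphi_i$ and $\psi_j$ as elements of the reduced free product of
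$L^\infty(\Omega_1)$ and $L^\infty(\Omega_2)$, which is recalled in
Section~\ref{sec:free}.

\begin{theorem}\label{thm:main}
Suppose that the variables $X_x,Y_y$ are sufficiently independent. For every
noncommutative $*$-polynomial $P$ and every $\eps>0$, as $N\to\infty$,
\[
\PP\Big(\big|\,\|P(A,B)\|-\|P(\varphi,\psi)\|\,\big|>\eps\Big)\leq N^{-1+o(1)}.
\]
\end{theorem}

By a \emph{random set of density $\alpha$} we mean either a set containing each
residue independently with probability $\alpha$, or a uniformly chosen set of a
prescribed size $(\alpha+o(1))N$.

\begin{corollary}\label{cor:sub}
Let $S$ and $T$ be independent random sets of densities
$\alpha,\beta\in(0,1)$. The following limits hold in probability and in
expectation.
\begin{enumerate}
\item[(a)] If $\alpha+\beta\leq1$, then
$\|F_{S,T}\|\to\sqrt{\alpha(1-\beta)}+\sqrt{\beta(1-\alpha)}$.
\item[(b)] If $\alpha<\beta$, then the least of the $|S|$ singular values of
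$F_{S,T}$ tends to $\sqrt{\beta(1-\alpha)}-\sqrt{\alpha(1-\beta)}$.
\end{enumerate}
\end{corollary}

The limit in (a) is less than $1$ when $\alpha+\beta<1$. Hence, with probability
tending to one, random spikes and sines are linearly independent with bounded
condition number throughout this range. For $\alpha+\beta>1$ they are dependent
by a count of dimensions.

Since little independence is needed, we also get an arithmetic model.

\begin{corollary}\label{cor:phase}
Let $p$ run through the primes, and let $k_p\leq p$ be integers with
$k_p/\log p\to\infty$. Choose $f$ and $g$ independently and uniformly among the
polynomials over $\mathbb F_p$ of degree less than $k_p$. Set
\[
U=\diag\big(e(f(x)/p)\big)_x,\qquad V=F\diag\big(e(g(y)/p)\big)_yF^*.
\]
Then $\|P(U,V)\|\to\|P(u,v)\|$ in probability for every $*$-polynomial $P$. Here
$u,v$ are the generators of the free group of rank two in its regular
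representation.
\end{corollary}

\begin{remark}\label{rem:scope}\hspace{0.1cm}
\begin{enumerate}
\item[1.] Tropp further conjectured that the limit in
Corollary~\ref{cor:sub}(a), with $\alpha=\beta$, bounds the expected norm for
each finite $N$. We do not address that inequality.
\item[2.] Our proof compares cyclic groups of many different orders. It does
not cover the Walsh--Hadamard matrix or general Hadamard matrices.
\item[3.] Corollary~\ref{cor:phase} needs only $(\log p)^{2+o(1)}$ random bits,
but it is not a deterministic construction. For permutation matrices, O'Donnell
and Wu \cite{OW} obtained an algorithmic derandomization, in which limited
independence is also used.
\end{enumerate}
\end{remark}

\subsection{An overview of the proof}
Take $P$ self-adjoint and scaled so that $H=P(A,B)$ always has norm at most
$1$. Let $\rho$ be the norm of $P$ in the free product, and let $\tau$ be the
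trace there. An eigenvalue away from $[-\rho,\rho]$ can be detected by a
nonnegative polynomial $h$ of degree $q\asymp\log N$, which is bounded by $1$ on
$[-1,1]$ and by $N^{-2}$ near $[-\rho,\rho]$. We have to show that
$\E\Tr h(H)=o(1)$.

\subsubsection{The character sum}
Expanding the trace and taking expectations leaves complete sums of bilinear
phases. They can be evaluated exactly, and the outcome is
\[
N^{-1}\E\Tr h(H)=\tau(h(P))+\sum_\iota c_\iota N^{-\theta_\iota}
\prod_{i=1}^{\rk M_\iota}\frac{\gcd(d_i,N)}{N},
\]
where $M_\iota$ is an integer matrix with elementary divisors $d_i$. Our bound
for $\sum|c_\iota|$ is $\exp(O(q\log q))$, which exceeds every power of $N$. So
we need cancellation among the terms.

\subsubsection{Large rank}
Each unit of rank saves almost a factor $N$. The terms of rank greater than
about $\sqrt q$ are therefore negligible as soon as
$\log N\geq C\sqrt q\log q$.

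\subsubsection{Small rank}
For the other terms the elementary divisors are at most
$D=\exp(O(\sqrt q\log q))$. Their sum has the shape
\[
\sum_{j\mid N,\ j\leq D}\Phi_j(1/N),
\]
with polynomials $\Phi_j$ that do not depend on $N$. We bound each $\Phi_j$ by
using the same model in the auxiliary orders $gp$, where $g\mid j$ and $p$ is
prime. In those orders the trivial bound $\|h(H)\|\leq1$ is enough. Markov's
inequality then gives
\[
\E\Tr h(H)=N\tau(h(P))+\nu(h(P))+O\big(e^{C\sqrt q\log q}N^{-1}\big)
\]
for a linear functional $\nu$. When $q\asymp\log N$, the error is
$N^{-1+o(1)}$.

\subsubsection{The secondary term}
The functional $\nu$ is supported on words made of a few blocks and their
mirror images. Cauchy's inequality, applied to each pair of blocks, shows that
$\nu(h(P))$ is controlled by the values of $h$ near $[-\rho,\rho]$.

\begin{remark}
The plan of deducing a $1/N$-expansion from Markov's inequality, and then
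locating the support of the secondary term, is due to \cite{CGTH}. That paper
also uses the device of cutting a word into blocks to bound the secondary term;
see \cite{MS} for a general treatment of this step. Magee, Puder and van Handel
\cite{MPH} extended the method to expected traces which are only approximately
rational. What is new here is the treatment of the dependence on the divisors
of $N$, by truncation in the rank and M\"obius inversion. It replaces the
polynomial loss in $q$ of \cite{CGTH} by a subexponential one, which is still
affordable.
\end{remark}

\subsection{Notations and conventions}
We write $e(t)=\exp(2\pi it)$, and $\Tr$ is the unnormalized trace. The rank
$\rk M$ of an integer matrix is its rank over $\Q$. For a polynomial $h$ we put
$\|h\|=\sup_{[-1,1]}|h|$. The constants $C,C_0,C_1$ and all implied constants
may depend on $P$ and on the probability spaces, but never on $N$ or $h$. The
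value of $C$ may change from line to line. \emph{Markov's inequality} for
polynomials is the bound
\begin{equation}\label{eq:markov}
\sup_{[0,t]}|\Phi'|\leq\frac{2m^2}{t}\sup_{[0,t]}|\Phi|
\qquad(\deg\Phi\leq m).
\end{equation}

\section{Free products}\label{sec:free}

The facts in this section are standard; see \cite{VDN}. The reduced free product
of $L^\infty(\Omega_1)$ and $L^\infty(\Omega_2)$ is a $C^*$-algebra generated by
these two algebras, with a faithful tracial state $\tau$. On each of the two
algebras $\tau$ is the integral, and $\tau$ vanishes on every alternating product
of functions of mean zero. These rules determine $\tau$ on all polynomials. By
faithfulness, a self-adjoint element $P$ satisfies
\begin{equation}\label{eq:norm}
\|P\|=\lim_{n\to\infty}\tau(P^{2n})^{1/2n}.
\end{equation}
In particular, the norm of a polynomial is the same whether it is computed in
this free product or in the free product of two subalgebras containing its
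variables.

If $\varphi$ and $\psi$ are indicator functions of sets of measures
$\alpha,\beta\in(0,1)$, then the spectral measure of $\varphi\psi\varphi$ is
known explicitly \cite[Chapter 3]{VDN}. It gives
\begin{equation}\label{eq:proj}
\|\varphi\psi\|=s(\alpha,\beta):=
\begin{cases}
\sqrt{\alpha(1-\beta)}+\sqrt{\beta(1-\alpha)}&\text{if }\alpha+\beta\leq1,\\
1&\text{otherwise.}
\end{cases}
\end{equation}

Now let $\Omega_1,\Omega_2$ be finite, with no points of mass zero, and let
$\cA$ be the unital algebraic free product of $\C^{\Omega_1}$ and
$\C^{\Omega_2}$. For $i=1,2$, fix an orthonormal basis of the functions of mean
zero on $\Omega_i$, consisting of real functions. We call these two bases the
\emph{alphabets}, and their members \emph{letters}. A \emph{word} is a product
of letters taken alternately from the two alphabets. We write $|w|$ for the
length of $w$, and $\bar w$ for $w$ read backwards.

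The words, including the empty word $1$, form a basis of $\cA$. They are
orthonormal for $\langle Z,Z'\rangle=\tau(Z'^*Z)$. Let $\cH$ be the Hilbert
space completion. Then $\|P\|$ is the norm of left multiplication by $P$ on
$\cH$. Two letters of the same alphabet multiply by the rule
\begin{equation}\label{eq:mult}
aa'=1_{a=a'}+\sum_c\tau(aa'c)\,c,
\end{equation}
where $c$ runs over that alphabet.

\section{Setting up the problem}

\subsection{Reduction to finite probability spaces}
Approximate the functions $\varphi_i$ and $\psi_j$ uniformly by simple
functions. This changes $P(A,B)$ and $P(\varphi,\psi)$ by an arbitrarily small
amount in norm, uniformly in $N$. So it is enough to prove
Theorem~\ref{thm:main} when $\Omega_1$ and $\Omega_2$ are finite and have no
points of mass zero. The assignments
\[
\pi_N(a)=\diag\big(a(X_x)\big)_x\quad(a\in\C^{\Omega_1}),\qquad
\pi_N(b)=F\diag\big(b(Y_y)\big)_yF^*\quad(b\in\C^{\Omega_2})
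\]
extend to a random $*$-representation $\pi_N$ of $\cA$. We must compare
$\|\pi_N(P)\|$ with $\|P\|$ for $P\in\cA$.

Passing to $P^*P$, we may take $P$ self-adjoint. The triangle inequality bounds
the norm of $P$ in all $*$-representations of $\cA$ at once, and we scale $P$ so
that this bound is $1$. For the rest of the proof of Theorem~\ref{thm:main} we
fix such a $P$, and an integer $L\geq1$ which bounds the lengths of the words in
$P$. We put
\[
H=\pi_N(P),\qquad\rho=\|P\|\leq1.
\]

\subsection{The expected trace}
For $Z\in\cA$ define
\[
\tau_N(Z)=N^{-1}\E\Tr\pi_N(Z),
\]
where the expectation is taken with \emph{fully independent} variables
$X_x,Y_y$. This is a trace on $\cA$. For every $N\geq1$ and every polynomial
$h$, the normalization of $P$ gives the trivial bounds
\begin{equation}\label{eq:trivial}
|\tau_N(h(P))|\leq\|h\|,\qquad|\tau(h(P))|\leq\|h\|.
\end{equation}
For a word $w$, the quantity $\Tr\pi_N(w)$ is a sum of terms which involve at
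most $|w|$ of the variables. Hence, in any sufficiently independent model,
\begin{equation}\label{eq:limited}
\E\Tr h(H)=N\tau_N(h(P))\qquad\text{if }L\deg h\leq k_N.
\end{equation}

\section{Evaluation of the character sum}

\subsection{Linear congruences}
For an integer matrix $M$ with $n$ columns, let $\delta_N(M)$ be the proportion
of $x\in(\Z/N\Z)^n$ with $Mx\equiv0\pmod N$. Let $r=\rk M$, and let
$d_1\mid\dots\mid d_r$ be the nonzero elementary divisors of $M$. The Smith
normal form shows that
\begin{equation}\label{eq:smith}
\delta_N(M)=\prod_{i=1}^r\frac{\gcd(d_i,N)}{N}.
\end{equation}
We say that $M$ is \emph{$m$-bounded} if each of its rows has $\ell^1$-norm at
most $m$.

\begin{lemma}\label{lem:minor}
Let $M$ be $m$-bounded and $0\leq j\leq\rk M$. Then
\[
d_1\cdots d_j\leq m^j\qquad\text{and}\qquad\delta_N(M)\leq(m/N)^j.
\]
\end{lemma}

\begin{proof}
The product $d_1\cdots d_j$ divides every $j\times j$ minor of $M$. One of these
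minors is nonzero, and each is at most $m^j$ in absolute value. For the second
bound, estimate the first $j$ factors of \eqref{eq:smith} by $d_i/N$ and the
rest by $1$.
\end{proof}

\subsection{The expected trace of a word}

\begin{lemma}[Evaluation of $\tau_N(w)$]\label{lem:eval}
Let $m\geq2$, and let $w$ be a word with $1\leq|w|\leq m$. There is a finite
family of triples $(c_\iota,\theta_\iota,M_\iota)$, not depending on $N$, such
that
\[
\tau_N(w)=\sum_\iota c_\iota N^{-\theta_\iota}\delta_N(M_\iota)\qquad(N\geq1).
\]
Here $\sum_\iota|c_\iota|\leq m^{Cm}$, each $M_\iota$ is an $m$-bounded integer
matrix, and the $\theta_\iota$ are integers with
$1\leq\theta_\iota\leq m-\rk M_\iota$.
\end{lemma}

\begin{proof}
First let $|w|=2k$. As $\tau_N$ is a trace, we may rotate $w$ and assume that
$w=a_1b_1\cdots a_kb_k$, with the $a_i$ in the first alphabet. Multiplying out
the matrices, with $x_{k+1}=x_1$, we get
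\[
\tau_N(w)=\frac1{N^{k+1}}\sum_{x,y\in(\Z/N\Z)^k}
\E\Big[\prod_ia_i(X_{x_i})\Big]\,\E\Big[\prod_ib_i(Y_{y_i})\Big]\,
e\Big(\frac1N\sum_iy_i(x_i-x_{i+1})\Big).
\]
For a partition $\lambda$ of $\{1,\dots,k\}$, let $\kappa_\lambda(a)$ be the
product, over the blocks $I$ of $\lambda$, of the classical joint cumulants of
$(a_i)_{i\in I}$. Mixed cumulants of independent variables vanish, so
\[
\E\prod_ia_i(X_{x_i})=\sum_\lambda\kappa_\lambda(a)\,
1_{x\text{ is constant on each block of }\lambda}.
\]
Letters have mean zero, and therefore only partitions without singletons
contribute. Expand the second expectation in the same way, with a partition
$\sigma$.

Given $\lambda$ and $\sigma$, there is one variable $x_I$ for each
$I\in\lambda$ and one variable $y_J$ for each $J\in\sigma$. The phase becomes
$N^{-1}\sum_{I,J}y_JM_{JI}x_I$, where $M=M(\lambda,\sigma)$ has entries
\begin{equation}\label{eq:M}
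M_{JI}=\#\{i\in J:i\in I\}-\#\{i\in J:i+1\in I\},
\end{equation}
indices being read modulo $k$. The sum over the $y_J$ detects the congruence
$Mx\equiv0$. Writing $|\lambda|$ for the number of blocks, we obtain
\begin{equation}\label{eq:even}
\tau_N(w)=\sum_{\lambda,\sigma}\kappa_\lambda(a)\kappa_\sigma(b)\,
N^{-(k+1-|\lambda|-|\sigma|)}\,\delta_N\big(M(\lambda,\sigma)\big).
\end{equation}

Since $|\lambda|,|\sigma|\leq k/2$, the exponent
$\theta=k+1-|\lambda|-|\sigma|$ is at least $1$. Since $\rk M\leq|\lambda|$, we
have $\theta+\rk M\leq k$. The row $J$ of $M$ has $\ell^1$-norm at most
$2|J|\leq m$. The formula for cumulants in terms of moments bounds a joint
cumulant of $n$ letters by $(Cn)^n$, and there are at most $k^k$ partitions.
This proves the lemma for words of even length.

A word of length one has $\tau_N(w)=0$. A longer word of odd length has the form
$aza'$, with $a,a'$ in the same alphabet. The trace property and \eqref{eq:mult}
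give
\begin{equation}\label{eq:odd}
\tau_N(aza')=1_{a=a'}\,\tau_N(z)+\sum_c\tau(aa'c)\,\tau_N(zc).
\end{equation}
Here $zc$ is a word of even length, and $z$ is a shorter word of odd length. By
iteration, $\tau_N(w)$ is a linear combination of the values of $\tau_N$ on
$O(m)$ nonempty words of even length less than $m$, with bounded coefficients.
The lemma follows.
\end{proof}

By Lemma~\ref{lem:minor}, a fixed matrix $M\neq0$ has $\delta_N(M)=O(1/N)$. So
the limit
\begin{equation}\label{eq:nu}
\nu(Z)=\lim_{N\to\infty}N\big(\tau_N(Z)-\tau(Z)\big)
\end{equation}
exists for every $Z\in\cA$. In the notation of Lemma~\ref{lem:eval}, $\nu(w)$ is
the sum of those $c_\iota$ for which $\theta_\iota=1$ and $M_\iota=0$. We call
the linear functional $\nu$ the \emph{secondary term}.

\section{The terms of large rank}\label{sec:large}

Let $h$ be a real polynomial of degree at most $q$, where $q\geq2$, and put
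$m=Lq$. The element $h(P)$ is a linear combination of at most $C^m$ words, each
of length at most $m$. By orthonormality, its coefficients are bounded by
$\tau(h(P)^2)^{1/2}\leq\|h\|$. The coefficient of the empty word is
$\tau(h(P))$. Thus Lemma~\ref{lem:eval} gives
\begin{equation}\label{eq:expand}
\tau_N(h(P))-\tau(h(P))=\sum_\iota c_\iota N^{-\theta_\iota}\delta_N(M_\iota),
\qquad\sum_\iota|c_\iota|\leq m^{C_0m}\|h\|,
\end{equation}
with $\theta_\iota$ and $M_\iota$ as in that lemma. We introduce the parameters
\[
r_0=4\lceil\sqrt m\rceil,\qquad D=m^{r_0},\qquad R=D^{C_1}.
\]
The constant $C_1\geq C_0+1$ is to be large enough for Lemma~\ref{lem:primes}
below. Note that $D\leq R\leq\exp(C\sqrt q\log q)$.

\begin{lemma}[Large rank]\label{lem:large}
If $N\geq R$, the terms of \eqref{eq:expand} with $\rk M_\iota>r_0$ contribute
at most $\|h\|N^{-2}$ in absolute value.
\end{lemma}

\begin{proof}
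By Lemma~\ref{lem:minor}, their contribution is at most
$m^{C_0m+r_0}N^{-r_0}\|h\|$. We have $4\leq r_0\leq4m$ and $r_0^2\geq16m$. Hence
\[
N^{-r_0}\leq R^{-r_0/2}N^{-2}\leq m^{-8C_1m}N^{-2},
\]
and $C_0m+r_0\leq8C_1m$.
\end{proof}

\section{The terms of small rank}

We keep the notation of Section~\ref{sec:large}. Our aim is the following
expansion.

\begin{proposition}\label{prop:exp}
There is a constant $C$ such that, with $\cE(q)=\exp(C\sqrt q\log q)$,
\begin{align}
|\nu(h(P))|&\leq\cE(q)\|h\|,\label{eq:nubound}\\
\Big|\tau_N(h(P))-\tau(h(P))-\frac{\nu(h(P))}N\Big|
&\leq\frac{\cE(q)\|h\|}{N^2}\label{eq:second}
\end{align}
for all $N\geq1$, all $q\geq2$, and all real polynomials $h$ of degree at most
$q$.
\end{proposition}

We first show that a polynomial is controlled by its values at reciprocals of
primes.

\begin{lemma}\label{lem:primes}
If $C_1$ exceeds an absolute constant, then every polynomial $\Phi$ of degree at
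most $m$ satisfies
\[
\sup_{[0,1/R]}|\Phi|\leq2\sup_{p>R,\ p\text{ prime}}|\Phi(1/p)|.
\]
\end{lemma}

\begin{proof}
We use the prime number theorem in the form
$\sum_{p\leq u}\log p=u+O(u/\log^5u)$. For $u\geq R$ we have
$\log u\geq C_1\sqrt m$, so the error term is $O(C_1^{-5}um^{-5/2})$. For large
$C_1$, the interval $(u,u+u/(4m^2)]$ therefore contains a prime.

Given $0<t\leq1/R$, take $u=1/t$. We find a prime $p>R$ with
$|t-1/p|\leq1/(4m^2R)$. By \eqref{eq:markov},
\[
|\Phi(t)|\leq|\Phi(1/p)|+\tfrac12\sup_{[0,1/R]}|\Phi|.
\]
Now take the supremum over $t$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:exp}]
Consider a term of \eqref{eq:expand} with $r=\rk M_\iota\leq r_0$. By
Lemma~\ref{lem:minor}, the group $\prod_{i\leq r}\Z/d_i\Z$ has order at most
$D$. Let $n_j(M_\iota)$ be the number of its elements of exact order $j$.
Counting the elements killed by $N$, we have
\[
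\prod_{i\leq r}\gcd(d_i,N)=\sum_{j\mid N,\ j\leq D}n_j(M_\iota).
\]
For $j\leq D$, define
\[
\Phi_j(t)=\sum_{\iota:\ \rk M_\iota\leq r_0}
c_\iota\,n_j(M_\iota)\,t^{\theta_\iota+\rk M_\iota}.
\]
These polynomials have degree at most $m$ and do not depend on $N$. They vanish
at $0$. A linear term requires $\theta_\iota=1$ and $M_\iota=0$, in which case
the group is trivial. Hence
\begin{equation}\label{eq:linear}
\Phi_1'(0)=\nu(h(P)),\qquad\Phi_j'(0)=0\quad(j>1).
\end{equation}
From \eqref{eq:smith}, \eqref{eq:expand} and Lemma~\ref{lem:large} we get
\begin{equation}\label{eq:approx}
\Big|\tau_N(h(P))-\tau(h(P))-\sum_{j\mid N,\ j\leq D}\Phi_j(1/N)\Big|
\leq\frac{\|h\|}{N^2}\qquad(N\geq R).
\end{equation}

Next we bound the $\Phi_j$ one at a time. For $g\leq D$, put
$\Psi_g=\sum_{j\mid g}\Phi_j$. Apply \eqref{eq:approx} with $N=gp$, where $p>R$
is prime. As $p>D$, the divisors of $gp$ not exceeding $D$ are precisely the
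divisors of $g$. In view of \eqref{eq:trivial}, this gives
\[
|\Psi_g(1/(gp))|\leq3\|h\|.
\]
Lemma~\ref{lem:primes}, applied to $t\mapsto\Psi_g(t/g)$, shows that
$|\Psi_g|\leq6\|h\|$ on $[0,1/(gR)]$. This interval contains
$\mathcal I=[0,1/(DR)]$. By M\"obius inversion,
\[
\Phi_j=\sum_{g\mid j}\mu(j/g)\Psi_g,\qquad\text{and so}\qquad
\sup_{\mathcal I}|\Phi_j|\leq6D\|h\|.
\]

Now let $N$ be arbitrary, and put $\Theta=\sum_{j\mid N,\,j\leq D}\Phi_j$. Then
$|\Theta|\leq6D^2\|h\|$ on $\mathcal I$. Two applications of \eqref{eq:markov}
give
\[
\sup_{\mathcal I}|\Theta'|\leq12m^2D^3R\,\|h\|,\qquad
\sup_{\mathcal I}|\Theta''|\leq24m^4D^4R^2\,\|h\|.
\]
We have $\Theta(0)=0$, and $\Theta'(0)=\nu(h(P))$ by \eqref{eq:linear}. The
first of the two bounds proves \eqref{eq:nubound}. If $N\geq DR$, then
\eqref{eq:second} follows from the second bound, Taylor's formula and
\eqref{eq:approx}. If $N<DR$, then the left side of \eqref{eq:second} is at most
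\[
(2+12m^2D^3R)\|h\|\leq(2+12m^2D^3R)(DR)^2\,\|h\|N^{-2},
\]
which is again of the required form.
\end{proof}

\section{Estimate of the secondary term}

The bound \eqref{eq:nubound} involves the values of $h$ on the whole of
$[-1,1]$. In this section we replace that interval by a neighbourhood of
$[-\rho,\rho]$.

\subsection{The support of $\nu$}
A \emph{pattern} is a division of the positions of a word into at most $11$
consecutive blocks, possibly empty, together with a matching of some of the
blocks in pairs of equal length. Every unmatched block must have length one. A
word \emph{fits} the pattern if matched blocks carry mutually reversed subwords.

\begin{lemma}\label{lem:support}
Every word satisfies $\nu(w)\ll|w|^2$. If $\nu(w)\neq0$, then $w$ fits some
pattern.
\end{lemma}

\begin{proof}
We have $\nu(1)=0$. Let $|w|=2k\geq2$. By \eqref{eq:even}, $\nu(w)$ is the sum
of $\kappa_\lambda(a)\kappa_\sigma(b)$ over the partitions $\lambda,\sigma$
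into pairs for which $M(\lambda,\sigma)=0$. Since the letters are real and
orthonormal, a summand equals $1$ if paired positions carry equal letters, and
$0$ otherwise. We claim that $0\leq\nu(w)\leq k$, and that $\nu(w)\neq0$ forces
\begin{equation}\label{eq:shape}
w=u\,a\,\bar u\,v\,a\,\bar v
\end{equation}
for a letter $a$ and possibly empty words $u,v$. For odd $k$ there are no
partitions into pairs. For $k=2$ there is just one choice of $\lambda$ and
$\sigma$. It forces $w=abab$, which has the form \eqref{eq:shape}.

Let $k\geq4$. Read the $2k$ positions of $w$ cyclically, and record the pair
containing each of them. This gives a closed walk on the $k$ pairs of $\lambda$
and $\sigma$, which visits each pair twice. By \eqref{eq:M}, the condition $M=0$
says that the walk steps from $I$ to $J$ as often as from $J$ to $I$. Join $I$
and $J$ by that many edges. The resulting multigraph is connected and
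$2$-regular, so it is a cycle of length $k$. The walk crosses each edge once in
each direction.

At a given vertex, the walk either goes straight on at both visits, or turns
back at both visits. If it never turned, it would miss one of the two
directions. If it turned at two different vertices, it would stay on a proper
arc of the cycle. So it turns at exactly one vertex. From there it goes once
round the cycle and then retraces its steps.

Consequently there is an $i\in\{1,\dots,k\}$ such that the positions $i$ and
$i+k$ are paired, and the positions $i+j$ and $i-j$ (modulo $2k$) are paired for
$0<j<k$. This description is unaffected by rotating $w$. There are at most $k$
such pairings, and each gives \eqref{eq:shape} with $|u|=i-1$ and $|v|=k-i$. The
claim follows.

Now let $|w|$ be odd. The recursion \eqref{eq:odd} also holds for $\nu$, and
$\nu$ vanishes on single letters. Iterating, we get $\nu(w)\ll|w|^2$. We also
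see that $\nu(w)\neq0$ implies
\[
w=t\,a'\,z\,a''\,\bar t,
\]
where $t$ is a word, $a',a''$ are letters, and $zc$ has the form
\eqref{eq:shape} for some letter $c$. Deleting the last letter of
\eqref{eq:shape} leaves $z=ua\bar u$ if $v$ is empty, and
$z=ua\bar u\,c\,v'a\overline{v'}$ if $v=cv'$. In either case $w$ fits a pattern.
\end{proof}

\subsection{Separation of the blocks}
We regard a vector $\zeta\in\cH$ as a function on words, through
$\zeta(w)=\langle\zeta,w\rangle$.

\begin{lemma}\label{lem:separate}
Let $n\geq0$, $J\geq1$ and $m_1,\dots,m_J\geq0$ be integers. There is a finite
family of vectors $\zeta_{\iota,i}\in\cH$ with
\[
\sum_\iota\prod_{i=1}^J\|\zeta_{\iota,i}\|\leq\big(C(n+1)\big)^{J-1}\rho^n,
\]
such that, for every word $w=w_1\cdots w_J$ cut into blocks of lengths
$|w_i|=m_i$,
\[
\langle P^n,w\rangle=\sum_\iota\prod_{i=1}^J\zeta_{\iota,i}(w_i).
\]
\end{lemma}

\begin{proof}
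Let $W$ be the finite set of words of length at most $2L$. For $j\geq0$, define
$\Delta\colon\cH\to\cH\otimes\cH$ as follows. It kills the words of length less
than $j$. It sends any other word to $w'\otimes w''$, where $w''$ consists of
the last $j$ letters and $w'$ of the preceding ones. Then $\|\Delta\|\leq1$, so
the operator
\[
K=\Delta P-(P\otimes1)\Delta
\]
has norm at most $2\rho$.

By \eqref{eq:mult}, left multiplication by $P$ can alter or cancel only the
first $L$ letters of a word. So $K$ kills every word of length greater than
$j+L$. On a word of length at most $j+L$, both terms of $K$ produce tensors whose
first factors lie in $W$. Therefore the range of $K$ is contained in
$\operatorname{span}(W)\otimes\cH$.

Apply the telescoping identity
\[
\Delta P^n=(P^n\otimes1)\Delta+\sum_{t=0}^{n-1}(P^t\otimes1)KP^{n-1-t}
\]
to a word $z\in W$. Since $\Delta z$ also lies in
$\operatorname{span}(W)\otimes\cH$, we obtain
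\begin{equation}\label{eq:split}
\Delta P^nz=\sum_{t=0}^n\sum_{z'\in W}P^tz'\otimes\zeta_{t,z'},
\qquad\|\zeta_{t,z'}\|\leq2\rho^{n-t}.
\end{equation}

We now prove the lemma by induction on $J$, with $C=2|W|$, for all the vectors
$P^nz$ with $n\geq0$ and $z\in W$. The case $J=1$ is the bound
$\|P^nz\|\leq\rho^n$. For $J>1$, take $j=m_J$ in \eqref{eq:split}. It gives
\[
\langle P^nz,w_1\cdots w_J\rangle
=\sum_{t,z'}\langle P^tz',w_1\cdots w_{J-1}\rangle\,\zeta_{t,z'}(w_J),
\]
and we apply the inductive hypothesis to each $P^tz'$. The statement of the
lemma is the case $z=1$.
\end{proof}

\begin{corollary}\label{cor:growth}
For all $n\geq0$ we have $|\nu(P^n)|\leq C(n+1)^C\rho^n$.
\end{corollary}

\begin{proof}
The words occurring in $P^n$ have length at most $Ln$, and there are
$O((n+1)^{11})$ patterns of such lengths. By Lemma~\ref{lem:support}, it is
enough to bound the sum of $|\langle P^n,w\rangle|$ over the words fitting one
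pattern. Apply Lemma~\ref{lem:separate} to the blocks of this pattern. After
taking absolute values, we may drop the condition that adjacent blocks alternate
correctly, and the sum factors. By Cauchy's inequality, a matched pair of blocks
and an unmatched letter contribute, respectively,
\[
\sum_u|\zeta(u)||\zeta'(\bar u)|\leq\|\zeta\|\|\zeta'\|
\qquad\text{and}\qquad\sum_a|\zeta(a)|\ll\|\zeta\|.
\]
So each pattern contributes $O((n+1)^{10}\rho^n)$ to that sum.
\end{proof}

\subsection{Final estimate}

\begin{proposition}\label{prop:local}
For every $\eta>0$ there is a constant $C_\eta$ such that, for all polynomials
$h$,
\[
|\nu(h(P))|\leq C_\eta\sup\big\{|h(z)|:z\in\C,\
\operatorname{dist}(z,[-\rho,\rho])\leq\eta\big\}.
\]
\end{proposition}

\begin{proof}
By Corollary~\ref{cor:growth}, the series
$G(z)=\sum_{n\geq0}\nu(P^n)z^{-n-1}$ converges for $|z|>\rho$. Integrating over
a large circle, we have
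\begin{equation}\label{eq:cauchy}
\nu(h(P))=\frac1{2\pi i}\oint h(z)G(z)\,dz.
\end{equation}
Write $z\in\C\setminus[-1,1]$ as $z=(u+u^{-1})/2$ with $0<|u|<1$. The Chebyshev
polynomials $T_q$ satisfy
\[
\frac1{z-x}=\frac{2u}{1-u^2}\Big(1+2\sum_{q\geq1}T_q(x)u^q\Big).
\]
The coefficients of $T_q$ have absolute sum at most $3^q$, and $\nu(P^n)$ grows
at most polynomially. So for large $|z|$ we may replace each $x^n$ by
$\nu(P^n)$ in this identity and rearrange. As $\nu(1)=0$, the result is
\[
G(z)=\frac{4u}{1-u^2}\sum_{q\geq1}\nu(T_q(P))u^q.
\]
Since $\|T_q\|=1$, the bound \eqref{eq:nubound} shows that this series converges
for $|u|<1$. Its sum is thus holomorphic on $\C\setminus[-1,1]$.

This domain and $\{|z|>\rho\}$ have connected intersection, and their union is
$\C\setminus[-\rho,\rho]$. Hence $G$ continues holomorphically to the union. It
remains to move the contour in \eqref{eq:cauchy} to the curve at distance $\eta$
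from $[-\rho,\rho]$.
\end{proof}

\section{Proof of main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $0<\eps<1$. We begin with the upper bound for $\|H\|$. Let
$x_0\in[-1,1]$ with $|x_0|\geq\rho+\eps$, and put
\[
n=\lceil16\eps^{-2}\log N\rceil,\qquad
h(x)=\Big(1-\frac{(x-x_0)^2}4\Big)^n.
\]
Then $0\leq h\leq1$ on $[-1,1]$, and $h(x)\geq3/4$ for $|x-x_0|\leq n^{-1/2}$.

On $[-\rho,\rho]$ the expression in parentheses lies between $0$ and
$1-\eps^2/4$. If $x$ is moved from there by at most $\eta=\eps^2/16$ in the
complex plane, the expression changes by at most $2\eta$. So, within distance
$\eta$ of $[-\rho,\rho]$,
\[
|h|\leq(1-\eps^2/8)^n\leq N^{-2}.
\]
It follows that $\tau(h(P))\leq N^{-2}$, and Proposition~\ref{prop:local} gives
$|\nu(h(P))|\leq C_\eta N^{-2}$.

For large $N$ we have $2Ln\leq k_N$. Then \eqref{eq:limited} and
Proposition~\ref{prop:exp} yield
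\[
\E\Tr h(H)\leq\frac1N+\frac{C_\eta}{N^2}+\frac{\cE(2n)}N=N^{-1+o(1)},
\]
uniformly in $x_0$. If $H$ has an eigenvalue within $n^{-1/2}$ of $x_0$, then
$\Tr h(H)\geq3/4$. As $\Tr h(H)\geq0$ always, this event has probability at most
$N^{-1+o(1)}$. The set $\{\rho+\eps\leq|x|\leq1\}$ is covered by $O(\sqrt n)$
such intervals, and therefore
\[
\PP(\|H\|\geq\rho+\eps)\leq N^{-1+o(1)}.
\]

For the lower bound we may assume that $\rho>\eps$. By \eqref{eq:norm}, there is
a fixed $j$ with $\tau(P^{2j})>(\rho-\eps)^{2j}$. Put $Z_N=N^{-1}\Tr H^{2j}$.
Once $k_N\geq4Lj$, the mean and the variance of $Z_N$ are the same as in the
fully independent model. The mean tends to $\tau(P^{2j})$ by \eqref{eq:nu}.
Changing one of the $2N$ variables changes $H^{2j}$ by a matrix of bounded rank
and bounded norm, so it changes $Z_N$ by $O(1/N)$. By the Efron--Stein
inequality the variance is $O(1/N)$. Since $Z_N\leq\|H\|^{2j}$, Chebyshev's
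inequality gives
\[
\PP(\|H\|\leq\rho-\eps)\ll_\eps N^{-1}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sub}]
Let the $X_x$ and $Y_y$ be independent and uniform on $[0,1]$. Put
$S_\alpha=\{x:X_x\leq\alpha\}$ and $T_\beta=\{y:Y_y\leq\beta\}$. Take $\varphi$
and $\psi$ to be the indicator functions of $[0,\alpha]$ and $[0,\beta]$. Then
$\|AB\|=\|F_{S_\alpha,T_\beta}\|$. By Theorem~\ref{thm:main} and
\eqref{eq:proj}, this tends to $s(\alpha,\beta)$ in probability.

A uniform set $S$ of prescribed size can be realized as the set of positions of
the $|S|$ smallest values $X_x$, and similarly for $T$. For fixed small
$\eta>0$, with probability tending to one,
\[
S_{\alpha-\eta}\subset S\subset S_{\alpha+\eta},\qquad
T_{\beta-\eta}\subset T\subset T_{\beta+\eta}.
\]
The norm of a submatrix is nondecreasing in its sets of rows and columns, and
$s$ is continuous. So the limit is again $s(\alpha,\beta)$. This proves (a).

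For (b), let $T'$ be the complement of $T$, which is a random set of density
$1-\beta$. The rows of $F$ are orthonormal, so
\[
F_{S,T}F_{S,T}^*+F_{S,T'}F_{S,T'}^*=I.
\]
The square of the least singular value of $F_{S,T}$ is therefore
$1-\|F_{S,T'}\|^2$. As $\alpha+(1-\beta)<1$, part (a) shows that it tends to
\[
1-\Big(\sqrt{\alpha\beta}+\sqrt{(1-\alpha)(1-\beta)}\Big)^2
=\Big(\sqrt{\beta(1-\alpha)}-\sqrt{\alpha(1-\beta)}\Big)^2.
\]
All singular values lie in $[0,1]$, so the expectations converge as well.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:phase}]
By Lagrange interpolation, any $k_p$ of the $2p$ values $f(x),g(y)$ are
independent and uniform on $\mathbb F_p$. Let $\xi_x,\xi'_y$ be uniform on
$[0,1)$, independent of each other and of $f,g$. The points
\[
X_x=\frac{f(x)+\xi_x}p,\qquad Y_y=\frac{g(y)+\xi'_y}p
\]
are uniform on $\R/\Z$ and sufficiently independent. Apply
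Theorem~\ref{thm:main} with $\varphi(t)=\psi(t)=e(t)$. These are free Haar
unitaries in the free product, so $\|P(\varphi,\psi)\|=\|P(u,v)\|$. Finally,
$\|A-U\|$ and $\|B-V\|$ are at most $2\pi/p$, and hence
$\|P(A,B)-P(U,V)\|=O(1/p)$.
\end{proof}

\begin{thebibliography}{CGTH}

\bibitem[AF]{AF} G. W. Anderson and B. Farrell, \emph{Asymptotically liberating
sequences of random unitary matrices}, Adv. Math. \textbf{255} (2014), 381--413.

\bibitem[BBH]{BBH} A. S. Bandeira, M. T. Boedihardjo and R. van Handel,
\emph{Matrix concentration inequalities and free probability}, Invent. Math.
\textbf{234} (2023), 419--487.

\bibitem[BC]{BC} C. Bordenave and B. Collins, \emph{Eigenvalues of random lifts
and polynomials of random permutation matrices}, Ann. of Math. (2) \textbf{190}
(2019), 811--875.

\bibitem[CR]{CR} E. J. Cand\`es and J. Romberg, \emph{Quantitative robust
uncertainty principles and optimally sparse decompositions}, Found. Comput.
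Math. \textbf{6} (2006), 227--254.

\bibitem[CGTH]{CGTH} C.-F. Chen, J. Garza-Vargas, J. A. Tropp and R. van Handel,
\emph{A new approach to strong convergence}, arXiv:2405.16026.

\bibitem[CM]{CM} B. Collins and C. Male, \emph{The strong asymptotic freeness of
Haar and deterministic matrices}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{47}
(2014), 147--163.

\bibitem[DS]{DS} D. L. Donoho and P. B. Stark, \emph{Uncertainty principles and
signal recovery}, SIAM J. Appl. Math. \textbf{49} (1989), 906--931.

\bibitem[Fa]{Fa} B. Farrell, \emph{Limiting empirical singular value
distribution of restrictions of discrete Fourier transform matrices}, J. Fourier
Anal. Appl. \textbf{17} (2011), 733--753.

\bibitem[HT]{HT} U. Haagerup and S. Thorbj\o rnsen, \emph{A new application of
random matrices: $\mathrm{Ext}(C^*_{\mathrm{red}}(F_2))$ is not a group}, Ann.
of Math. (2) \textbf{162} (2005), 711--775.

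\bibitem[HZG]{HZG} M. Haikin, R. Zamir and M. Gavish, \emph{Random subsets of
structured deterministic frames have MANOVA spectra}, Proc. Natl. Acad. Sci. USA
\textbf{114} (2017), E5024--E5033.

\bibitem[Ku]{Ku} D. Kunisky, \emph{Generic MANOVA limit theorems for products of
projections}, arXiv:2301.09543.

\bibitem[MPH]{MPH} M. Magee, D. Puder and R. van Handel, \emph{Strong
convergence of uniformly random permutation representations of surface groups},
arXiv:2504.08988.

\bibitem[MS]{MS} M. Magee and M. de la Salle, \emph{Strong asymptotic freeness
of Haar unitaries in quasi-exponential dimensional representations},
arXiv:2409.03626.

\bibitem[OW]{OW} R. O'Donnell and X. Wu, \emph{Explicit near-fully X-Ramanujan
graphs}, Proc. 61st IEEE Symposium on Foundations of Computer Science, 2020.

\bibitem[Ta]{Ta} T. Tao, \emph{An uncertainty principle for cyclic groups of
prime order}, Math. Res. Lett. \textbf{12} (2005), 121--127.

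\bibitem[Tr]{Tr} J. A. Tropp, \emph{On the linear independence of spikes and
sines}, J. Fourier Anal. Appl. \textbf{14} (2008), 838--858.

\bibitem[TCSV]{TCSV} A. M. Tulino, G. Caire, S. Shamai and S. Verd\'u,
\emph{Capacity of channels with frequency-selective and time-selective fading},
IEEE Trans. Inform. Theory \textbf{56} (2010), 1187--1215.

\bibitem[VDN]{VDN} D. V. Voiculescu, K. J. Dykema and A. Nica, \emph{Free random
variables}, CRM Monograph Series, vol. 1, Amer. Math. Soc., 1992.

\end{thebibliography}

\end{document}
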